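\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ER}{\exists\mathbb{R}}
\newcommand{\UNSAT}{\mathrm{UNSAT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Strong hardness of approximation for the\\ Existential Theory of the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that graph realization, the problem of placing points so that given pairs are at given distances, stays $\ER$-hard when we may both discard almost all of the points and use polynomially many extra dimensions.

Stade's PCP theorem for the existential theory of the reals gives $\ER$-hardness of approximation within a factor very close to $1$. We obtain gaps that are arbitrarily large constants or polynomials. For every $\epsilon>0$ there are $D$ and $c>0$ such that it is $\ER$-hard to distinguish $n$-point instances that are realizable in $\R^D$ from instances in which no $\epsilon n$ points can be realized in dimension $n^c$. The same holds with ``$\epsilon n$ points'' replaced by ``a $\frac12+\epsilon$ fraction of the distances''. For instances realizable in $\R^3$, we get a polynomial gap in the dimension together with a constant gap in the fraction of distances.

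The main ingredient is a PCP theorem that remains sound when the prover may replace each real number in the proof by a vector of polynomial dimension.

We also show that $\ER$ has PCPs that read three real numbers and have perfect completeness and arbitrarily small soundness error. So systems of three-variable quadratic equations have no constant-factor approximation, even in non-deterministic polynomial time, unless $\text{NP}=\ER$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and related work}

\paragraph{The existential theory of the reals.}

The problem ETR asks whether a Boolean combination of polynomial equations and inequalities with integer coefficients has a real solution. The problems that reduce to it in polynomial time form the class $\ER$. This class contains NP and is believed to be larger. Its complete problems, many of them geometric, are surveyed in \cite{Compendium}. Showing that a gap problem is $\ER$-hard rules out even non-deterministic polynomial-time approximation algorithms, unless $\text{NP}=\ER$.

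\paragraph{PCPs over the reals.}

Baartse and Meer \cite{BM15} proved a PCP theorem in the Blum--Shub--Smale model. Stade \cite{Stade26} proved one for $\ER$ with a fixed, very simple set of constraints. He showed that for some $\epsilon_0>0$, it is $\ER$-hard to tell whether a system of equations $x=1$, $x+y=z$, $xy=1$ over $[\frac12,2]$ is satisfiable, or whether every assignment violates an $\epsilon_0$ fraction of it. Both proofs follow Dinur \cite{Dinur07}.

Stade's stated motivation was to obtain $\ER$-hardness of approximation for other problems. Dorfer, Hahn, Kirn, Miltzow and Vogtenhuber \cite{DHKMV26} transferred his gap to collinearity logic and partial order types, where it becomes $\epsilon_0/271872$. Gaps of this size rule out approximation schemes. They do not say whether a problem drops into NP once we settle for a coarse approximation.

\paragraph{Graph realization.}

A \emph{linkage} is a graph with a non-negative rational squared length on each edge. Parallel edges are allowed, and are counted with multiplicity. A \emph{placement} in $\R^d$ is any map from the vertices to $\R^d$. It \emph{realizes} an edge if the endpoints are at the prescribed distance. The linkage is \emph{realizable} in $\R^d$ if some placement realizes every edge.

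This is the basic problem of distance geometry, and it underlies sensor localization and molecular reconstruction. It is NP-hard on the line \cite{Saxe79} and $\ER$-complete in the plane \cite{Schaefer13}. There are three standard ways to relax it: discard some vertices, discard some edges, or increase the dimension. For the first two, see \cite{SWW17,BFGRS25,Fan26}, which deal with complete graphs.

\paragraph{Relaxing the dimension.}

With $n$ dimensions available for $n$ vertices, realizability is a semidefinite program. Minimizing the dimension is closely related to finding a low-rank positive semidefinite completion of a partial matrix. For that problem, Chawin and Haviv (see \cite{CH25}, improving on \cite{HMRW14}) showed that it is NP-hard to distinguish rank $d$ from rank $2^{(1-o(1))d/2}$, for large constant $d$.

\subsection{Our results}

Our main result says that graph realization remains $\ER$-hard when these relaxations are combined and taken very far. All of our reductions are deterministic and run in polynomial time.

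\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there are $D\in\mathbb{N}$ and $c>0$ such that linkages realizable in $\R^D$ are $\ER$-hard to distinguish from each of the following classes, where $n$ is the number of vertices:
\begin{enumerate}
\item[(a)] linkages in which no set of at least $\epsilon n$ vertices induces a linkage realizable in $\R^{\lfloor n^c\rfloor}$,
\item[(b)] linkages in which no placement in $\R^{\lfloor n^c\rfloor}$ realizes a $\frac12+\epsilon$ fraction of the edges.
\end{enumerate}
\end{theorem}

If we only ask for some constant gap in the number of edges, then we can take $D=3$.

\begin{theorem}\label{thm:three}
There is a constant $c>0$ such that it is $\ER$-hard to distinguish $n$-vertex linkages realizable in $\R^3$ from those in which no placement in $\R^{\lfloor n^c\rfloor}$ realizes a $1-c$ fraction of the edges.
\end{theorem}

In particular, the least dimension in which a linkage is realizable is $\ER$-hard to approximate within a factor $n^{\Omega(1)}$. The dimension $n^c$ cannot be raised to $n$ in either theorem unless $\ER$ is closed under complement, because infeasibility of semidefinite programs is in $\ER$ \cite{Ramana97}.

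\paragraph{Three real queries.}

We also show that the soundness error of a real PCP can be made arbitrarily small while still reading only three real numbers and checking one equation. This is an analogue for $\ER$ of H\aa stad's three-query PCP \cite{Hastad01}, with perfect completeness.

\begin{theorem}\label{thm:queries}
Consider systems of real equations of the form $z=y+c_0+c_1x+c_2x^2$, with integers $c_0,c_1,c_2$. For every $\epsilon>0$, it is $\ER$-hard to distinguish satisfiable systems from systems in which no assignment satisfies an $\epsilon$ fraction of the equations. The coefficients can be bounded in terms of $\epsilon$.
\end{theorem}

By contrast, the constraints $x=1$, $x+y=z$, $xy=1$ have a non-deterministic $2$-approximation \cite{Stade26}.

\paragraph{Vector-valued proofs.}

All three theorems are derived from a single PCP theorem. A \emph{vector system} is a finite list, with repeats allowed, of equations of the forms
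\[x=e,\qquad x=y,\qquad x+y=z,\qquad \ip{x}{y}=\ip{z}{e}.\]
The variables in an equation need not be distinct. The system can be read in any dimension $d$, with variables in $\R^d$ and $e$ a fixed unit vector. We write $\UNSAT_d(\psi)$ for the least fraction of equations of $\psi$ violated by an assignment in $\R^d$. For $d=1$ and $e=1$ we have an ordinary system of real equations. A solution of that system with values in $[-M,M]$ is called an \emph{$M$-bounded solution}.

\begin{theorem}\label{thm:vector}
There are a constant $\alpha>0$ and an algorithm that, given an instance $\varphi$ of ETR and an integer $d\ge1$, runs in time polynomial in $|\varphi|$ and $d$ and outputs a vector system $\psi$ and an integer $M\ge 1$ such that:
\begin{itemize}
\item if $\varphi$ is satisfiable, then $\psi$ has an $M$-bounded solution,
\item if $\varphi$ is not satisfiable, then $\UNSAT_d(\psi)\ge\alpha$.
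\end{itemize}
\end{theorem}

The case $d=1$ is a form of Stade's theorem. The important point is that the running time is polynomial in $d$ while $\alpha$ does not depend on $d$.

\paragraph{Techniques and their sources.}

A low-rank positive semidefinite moment matrix comes from actual real points, by the flat extension theorem of Curto and Fialkow \cite{CF96}. Using this directly for rank $d$ takes all monomials of degree up to $d$, which is too many. Guruswami, Ren and Tang \cite{GRT26} use moment matrices to get NP-hardness of a rank gap $d$ over finite fields, with size $n^{O(\log d)}$.

In Section~\ref{sec:moment} we keep only the powers of one interpolating polynomial $f(t)$, and their products with $f'(t)$ and $f'(t)^2$. Moments of an interpolating polynomial were used in recent NP-hardness proofs for lattice problems \cite{OpenAI26,HS26}, and we borrow that idea. Our new step is to differentiate in $t$. This shows that the atoms of the moment sequence do not move, and so produces a real solution.

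In Section~\ref{sec:amplify} we amplify the gap, following the plan of \cite{Dinur07,BM15,Stade26}. Stade's assignment tester uses the multiplicative group of the reals, so it does not apply to vectors. Ours uses linearity tests \cite{BLR93} on nested boxes, as in \cite{RS92,BM15}, and one inner product test. Section~\ref{sec:gadgets} turns vector equations into geometric constraints and proves Theorem~\ref{thm:three}.

Gadgets alone cannot give Theorem~\ref{thm:main}, since discarding a small part of every gadget disables it. In Section~\ref{sec:line} we build a linkage out of lines, arranged so that \emph{any} three points of a line carry out a complete test. This symmetrization resembles Chan's direct sum of PCPs \cite{Chan16}. We analyze it with the multidimensional Szemer\'edi theorem. Theorem~\ref{thm:queries} is proved in Section~\ref{sec:queries}.

\paragraph{Limitations.}

The exponents $c$ are small, and we have not tried to optimize them. We do not know whether $D$ and $c$ in Theorem~\ref{thm:main} can be made independent of $\epsilon$, whether $\frac12$ can be lowered in part (b), or whether Theorem~\ref{thm:three} holds with $\R^2$ in place of $\R^3$.

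\section{Dinur's construction and parallel repetition}\label{sec:tools}

We use two known amplification results whose constants do not depend on the alphabet size. An assignment or a deterministic strategy uses only finitely many symbols, so both results apply to infinite alphabets.

A \emph{constraint graph of width $m$} is a multigraph in which each vertex owns $m$ variables, and each edge carries a set of vector equations among the variables at its ends. An edge is satisfied if all its equations hold. We define $\UNSAT_d$ and bounded solutions as before.

\begin{lemma}[Preprocessing and powering \cite{Dinur07,Radha06}]\label{lem:power}
There is a constant $\eta>0$ such that for each $t\in\mathbb{N}$ there is an $m$ with the following property. From a vector system $\psi$ we can compute in polynomial time a constraint graph $G$ of width $m$ with $\mathcal{O}_t(|\psi|)$ edges such that:
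\begin{itemize}
\item if $\psi$ has an $M$-bounded solution, then so does $G$,
\item $\UNSAT_d(G)\ge\eta\min(t\cdot\UNSAT_d(\psi),1)$ for every $d$.
\end{itemize}
\end{lemma}

To obtain this form, first turn $\psi$ into a graph of width $3$. It has a vertex for each variable, and a vertex for each equation that holds copies of the variables in that equation. Three edges per equation check the equation on the copies and compare the copies to the originals. This loses a factor of at most $3$ in $\UNSAT_d$. Then apply the first two steps of Dinur's construction with Radhakrishnan's analysis, as stated in \cite[Lemmas 4 and 5]{Stade26}. These steps only copy variables, add equalities and take conjunctions. So the graph produced is the same for all $d$, and bounded solutions stay bounded.

In a \emph{two-prover game}, a verifier draws a pair of questions from a finite distribution, sends one to each prover, and accepts or rejects based on the questions and answers. The \emph{value} is the best acceptance probability for provers who do not communicate. Randomness does not help the provers. In a \emph{projection game}, for each pair of questions and each answer of the first prover, at most one answer of the second prover is accepted. The \emph{$k$-fold repetition} plays $k$ independent copies at once, and accepts if all copies accept.

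\begin{lemma}[Parallel repetition \cite{Rao11,DS14}]\label{lem:repetition}
If a projection game has value at most $1-\beta$, then its $k$-fold repetition has value at most $(1-\beta^2/16)^k$.
\end{lemma}

We write $[N]=\{1,\dots,N\}$. We will often use the Schwartz--Zippel lemma: a non-zero polynomial of degree $s$ vanishes on at most an $s/N$ fraction of $[N]^k$. We also use the fact that translating the uniform distribution on $[N]^k$ by $w\in\Z^k$ changes it by at most $\|w\|_1/N$ in total variation distance.

\section{Assignment testers and gap amplification}\label{sec:amplify}

Our main technical lemma handles the dimension, but gives no gap in the number of equations.

\begin{lemma}\label{lem:dimension}
Given an instance $\varphi$ of ETR and $d\ge1$, we can compute in time polynomial in $|\varphi|$ and $d$ a vector system $\psi$ and an integer $M\ge1$ such that:
\begin{itemize}
\item if $\varphi$ is satisfiable, then $\psi$ has an $M$-bounded solution,
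\item if $\psi$ has a solution in $\R^d$, then $\varphi$ is satisfiable.
\end{itemize}
\end{lemma}

We postpone the proof to Section~\ref{sec:moment}. To get from here to Theorem~\ref{thm:vector}, we need an assignment tester whose soundness does not depend on the dimension.

\begin{lemma}\label{lem:tester}
For each $m$ there is a constant $C$ with the following property. From a constraint graph $G$ of width $m$ we can compute in polynomial time a vector system $\psi$ with at most $C|E(G)|$ equations such that:
\begin{itemize}
\item if $G$ has an $M$-bounded solution with $M\ge1$, then $\psi$ has a $CM^2$-bounded solution,
\item $\UNSAT_d(\psi)\ge\frac1{800}\UNSAT_d(G)$ for every $d$.
\end{itemize}
\end{lemma}

\begin{proof}
For each vertex $u$ and each $a\in[4]^m$, create a variable $F_u(a)$. Now fix an edge $(u,v)$. Let $X_1,\dots,X_m$ and $X_{m+1},\dots,X_{2m}$ be indeterminates standing for the variables of $u$ and of $v$. To each equation on the edge we associate a polynomial $X_i-1$, $X_i-X_j$, $X_i+X_j-X_k$ or $X_iX_j-X_k$, according to its type.

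Let $B(s)$ be the set of polynomials of degree at most $2$ with integer coefficients in $[-s,s]$. With $a$ uniform in $[4]^{2m}$, let $\mu_1,\dots,\mu_4$ be the distributions of
\[\sum_{i\le m}a_iX_i,\qquad \sum_{i>m}a_iX_i,\qquad \ell=\sum_{i\le 2m}a_iX_i,\qquad \ell^2.\]
Let $\mu_5$ be the distribution of $1$ plus the sum of a uniformly random subset of the polynomials of the edge. Choose $s_0$, depending only on $m$, so that all five are supported in $B(s_0)$.

Put $\gamma=\frac1{100}$. Choose $s_1$ and then $s_2$ so that, for $i=1,2$, translating by an element of $B(s_{i-1})$ changes the uniform distribution on $B(s_i)$ by at most $\gamma/2$.

The edge gets variables $Z(p)$ for $p\in B(s_0)$, $A(w)$ for $w\in B(s_0+s_1)$ and $H(y)$ for $y\in B(s_1+s_2)$. For $p$ in the support of $\mu_1$ or $\mu_2$, the variable $Z(p)$ is identified with the corresponding entry of $F_u$ or $F_v$. With $w\in B(s_1)$ and $y\in B(s_2)$ uniform, there are eight tests:
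\begin{enumerate}
\item[(i)] $H(y)+A(w)=H(y+w)$,
\item[(ii)] $A(w)+Z(p)=A(w+p)$ with $p\sim\mu_i$, one test for each $i\in[5]$,
\item[(iii)] $\ip{Z(\ell)}{Z(\ell)}=\ip{Z(\ell^2)}{e}$ with $\ell\sim\mu_3$,
\item[(iv)] $Z(p)=e$ with $p\sim\mu_5$.
\end{enumerate}
The system $\psi$ lists all outcomes of all tests, with repeats so that every test on every edge has the same weight. Given a bounded solution of $G$, we satisfy $\psi$ by giving each variable the value of the polynomial that indexes it.

For soundness, take an assignment in $\R^d$. Two different linear maps agree on at most a quarter of $[4]^m$. So there is at most one tuple $x_1,\dots,x_m\in\R^d$ with $F_u(a)=\sum_ia_ix_i$ for at least $96\%$ of the $a$. Assign this tuple to $u$ if it exists, and anything otherwise. We claim that this satisfies every edge on which less than $\frac1{800}$ of the equations fail. The lemma follows from this claim.

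On such an edge each test fails with probability at most $\gamma$. Extend $A$ and $H$ by zero, and fix $p\in B(s_0)$. With probability at least $1-\frac52\gamma$, the equation in (i) holds for both $(w,y)$ and $(w+p,y)$, and then
\[A(w+p)-A(w)=H(y+w+p)-H(y+w).\]
The distribution of $(w,y+w)$ is within $\gamma/2$ of that of $(w,y)$. So $A(w+p)-A(w)=H(y+p)-H(y)$ with probability at least $1-3\gamma$. Fixing the best $y$ gives a vector $L(p)$ such that
\[\Pr_w[A(w+p)-A(w)=L(p)]\ge1-3\gamma.\]
Suppose $p,p',p+p'\in B(s_0)$. With probability at least $1-10\gamma$, this event holds for all of $(w,p)$, $(w+p,p')$ and $(w,p+p')$. Hence $L(p+p')=L(p)+L(p')$, and $L$ is the restriction of a linear map. By (ii), $Z(p)=L(p)$ with probability at least $1-4\gamma$ under each $\mu_i$. In particular, the tuples assigned to $u$ and $v$ consist of the vectors $L(X_i)$.

By (iii), $\|L(\ell)\|^2=\ip{L(\ell^2)}{e}$ with probability at least $1-9\gamma>\frac12$. Both sides are quadratic forms in $a$, so they are identical. That is, $\ip{L(X_i)}{L(X_j)}=\ip{L(X_iX_j)}{e}$ for all $i,j$.

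By (iv), $L(p)=e$ with probability more than $\frac12$ under $\mu_5$. If $L$ were non-zero on a polynomial of the edge, then toggling that polynomial in the subset would always change $L(p)$, and the probability would be at most $\frac12$. So $L$ vanishes on all polynomials of the edge, and $L(1)=e$. It follows that the vectors $L(X_i)$ satisfy the edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
Let $t=\lceil1600/\eta\rceil$ and $\alpha=\eta/800$. Lemmas~\ref{lem:power} and~\ref{lem:tester} turn a system $\psi$ into a system $\psi'$ that is larger by a constant factor and has $\UNSAT_d(\psi')\ge\min(2\,\UNSAT_d(\psi),\alpha)$.

Start with the output $(\psi_0,M_0)$ of Lemma~\ref{lem:dimension} and do this $j=\lceil\log_2|\psi_0|\rceil$ times. The result has polynomial size. If $\varphi$ is not satisfiable, then $\UNSAT_d(\psi_0)\ge1/|\psi_0|$, so the final value is at least $\alpha$. If $\varphi$ is satisfiable, then the final system has a solution bounded by $M=(CM_0)^{2^j}$, which has polynomially many bits.
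\end{proof}

\section{The moment encoding}\label{sec:moment}

This section proves Lemma~\ref{lem:dimension}.

\paragraph{A normal form.}

It is $\ER$-complete to decide systems of equations $x=1$, $x+y=z$, $xy=1$ over $[\frac12,2]$ \cite{AAM22}. The range of $x$ can be expressed by $2x-1=s_1^2$ and $2-x=s_2^2$ with new variables $s_1,s_2$. The equation $xy=1$ is equivalent to $(x+y)^2=x^2+y^2+2$. So we may assume that $\varphi$ has unrestricted real variables $x_1,\dots,x_n$, that it consists of affine equations with integer coefficients and equations $x_i^2=x_j$, and that all its solutions lie in $[-16,16]^n$.

\paragraph{Defining the encoding.}

Let $W$ be the space of real polynomials in $z,w$ with degree at most $2d+2$ in $z$ and at most $2$ in $w$. Given a solution of $\varphi$, let $f$ be the polynomial of degree less than $n$ with $f(i)=x_i$ for $i\in[n]$. We encode the solution by
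\[\Phi_t(p)=p(f(t),f'(t)),\qquad p\in W.\]
This is a polynomial in $t$ of degree at most $\Delta=(2d+4)n$.

Accordingly, for each monomial $p\in W$ the system $\psi$ has $\Delta+1$ variables. We regard them as the coefficients of a vector-valued polynomial $t\mapsto\Phi_t(p)$, and extend $\Phi_t$ linearly to $W$. We require the following, where the first three conditions are identities in $t$:
\begin{enumerate}
\item[(1)] $\Phi_t(1)=e$,
\item[(2)] $\ip{\Phi_t(p)}{\Phi_t(q)}=\ip{\Phi_t(pq)}{e}$ for all monomials $p,q$ with $pq\in W$,
\item[(3)] $\frac{d}{dt}\Phi_t(z^j)=j\,\Phi_t(z^{j-1}w)$ for $1\le j\le d$,
\item[(4)] each affine equation of $\varphi$ holds with $\Phi_i(z)$ in place of $x_i$ and $e$ in place of $1$, and $\Phi_i(z^2)=\Phi_j(z)$ for each equation $x_i^2=x_j$.
\end{enumerate}
We impose (2) at $t=0,\dots,2\Delta$, using new variables for the values of $\Phi_t$. All other conditions are linear equations whose integer coefficients have polynomially many bits. By repeated doubling, each can be written with polynomially many equations $x=e$, $x=y$ and $x+y=z$.

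The encoding of a solution of $\varphi$ satisfies this system. All its values are bounded by an integer $M=2^{\mathrm{poly}(|\varphi|,d)}$ that we can compute.

\paragraph{Decoding for one value of $t$.}

Now take a solution in $\R^d$. By bilinearity, (2) holds for all $p,q\in W$ with $pq\in W$.

Let $r$ be the least integer such that $\Phi_t(1),\dots,\Phi_t(z^r)$ are linearly dependent for every $t$. Then $1\le r\le d$. This is the only place where the dimension is used. There is an open interval $I$ on which $\Phi_t(1),\dots,\Phi_t(z^{r-1})$ are independent. For $t\in I$ there is a unique monic polynomial $m_t(z)$ of degree $r$ with $\Phi_t(m_t)=0$, and its coefficients are smooth in $t$. By (2),
\begin{equation}\label{eq:ideal}
\ip{\Phi_t(p)}{e}=0\quad\text{whenever $p\in W$ is divisible by $m_t$.}\tag{$*$}
\end{equation}

Identify $\R[z]/(m_t)$ with the polynomials of degree less than $r$, and give it the inner product $\ip{\Phi_t(p)}{\Phi_t(q)}$. By (2) and $\Phi_t(m_t)=0$, multiplication by $z$ is self-adjoint. Its minimal polynomial is $m_t$. So $m_t$ has distinct real roots $\lambda_1(t)<\dots<\lambda_r(t)$, and these are smooth in $t$.

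Let $\ell_k(t,z)$ be the Lagrange polynomial of degree $r-1$ in $z$ that is $1$ at $\lambda_k(t)$ and $0$ at the other roots. Define
\[E_k(t)=\Phi_t(\ell_k),\qquad D_k(t)=\Phi_t\big(\ell_k\cdot(w-\lambda_k'(t))\big).\]
For $k\ne l$, the product $\ell_k\ell_l$ is divisible by $m_t$. So by (2) and \eqref{eq:ideal}, the $E_k$ are pairwise orthogonal, and so are the $D_k$. The $E_k$ are non-zero by the choice of $I$.

If $p\in\R[z]$ has degree at most $2$, then $q=p-\sum_kp(\lambda_k)\ell_k$ is divisible by $m_t$ and $q^2\in W$. So $\|\Phi_t(q)\|^2=0$, that is,
\begin{equation}\label{eq:atoms}
\Phi_t(p)=\sum_kp(\lambda_k(t))\,E_k(t).\tag{$**$}
\end{equation}

\paragraph{Comparing different values of $t$.}

The decompositions \eqref{eq:atoms} are consistent with one another, for the following reason.

\begin{lemma}\label{lem:constant}
Each $E_k$ is constant on $I$.
\end{lemma}

\begin{proof}
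Let $p(t,z)$ be a polynomial in $z$ with smooth coefficients, such that $\partial_tp$ and $\partial_zp$ have degree less than $r$ in $z$. By (3), $\frac{d}{dt}\Phi_t(p)=\Phi_t(\partial_tp+w\,\partial_zp)$. Expanding $\partial_tp$ and $\partial_zp$ in the basis $\ell_k$, and using $\Phi_t(\ell_kw)=D_k+\lambda_k'E_k$, we get
\[\frac{d}{dt}\Phi_t(p)=\sum_k\Big(\frac{d}{dt}\,p(t,\lambda_k(t))\Big)E_k+\sum_k\partial_zp(t,\lambda_k(t))\,D_k.\]
First take $p=m_t$. The left side and the first sum vanish. The roots of $m_t$ are simple and the $D_k$ are orthogonal, so every $D_k$ is zero. Now take $p=\ell_l$. Each $\ell_l(t,\lambda_k(t))$ is constant, so both sums vanish, and $E_l'=0$.
\end{proof}

Define the linear functional $\tau(x)=\ip{x}{E_1}/\|E_1\|^2$, and let $g(t)=\tau(\Phi_t(z))$. By \eqref{eq:atoms}, we have $\tau(e)=1$ and $\tau(\Phi_t(z^2))=\lambda_1(t)^2=g(t)^2$ for $t\in I$. Since $\tau$ does not depend on $t$, both $\tau(\Phi_t(z^2))$ and $g(t)^2$ are polynomials in $t$. So they agree for all $t$. Applying $\tau$ to the equations in (4) shows that $x_i=g(i)$ is a real solution of $\varphi$. This proves Lemma~\ref{lem:dimension}.

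\section{Using distances and inner products to check equations}\label{sec:gadgets}

The gadgets in this section must be satisfiable in low dimension and sound in every dimension.

\subsection{Linkages in three dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $\psi$ and $M$ from Theorem~\ref{thm:vector} with $d=|\varphi|$, and let $\rho=4M$. The linkage has a vertex $O$, which we treat as the origin, a vertex $e$, and a vertex for each variable. A \emph{rod} $(P,S,Q)$ of length $2s$ consists of edges $PS$ and $SQ$ of length $s$ and an edge $PQ$ of length $2s$. It forces $S=\frac12(P+Q)$.

\emph{Midpoints.} To force $N=\frac12(P+Q)$ when $\|P-Q\|$ is unknown, we use a braced pantograph. Add vertices $C,P',Q',S,S'$, rods $(C,P',P)$ and $(C,Q',Q)$ of length $4\rho$, rods $(C,S,P')$ and $(Q',S',N)$ of length $2\rho$, and edges $P'N$ and $SS'$ of length $2\rho$.

The vectors $Q'-C$ and $N-P'$ have length $2\rho$, and so does their average $S'-S$. So they are equal, and $N=P'+Q'-C=\frac12(P+Q)$. Conversely, suppose that $N$ is the midpoint and $\|P-Q\|\le8\rho$. Then any $C$ at distance $4\rho$ from $P$ and $Q$ extends to a realization.

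\emph{Addition.} To force $x+y=z$, make one new vertex the midpoint of both $x,y$ and $O,z$. This also lets us express equalities and differences.

\emph{Orthogonality.} To force $x\perp y$, add vertices $A,B$, each at distance $\rho$ from both $O$ and $x$, and force $A+y=B$. Then $\ip{A}{x}=\ip{B}{x}$, so $x\perp y$. Conversely, let $x\perp y$ in $\R^3$ have length at most $\rho$. Take $A=\frac12(x-y)+\nu$ and $B=\frac12(x+y)+\nu$, where $\nu$ is orthogonal to $x$ and $y$ and $\|\nu\|^2=\rho^2-\frac14(\|x\|^2+\|y\|^2)$.

\emph{Inner products.} Adding the two conditions $(x+x')\perp(y-y')$ and $(x-x')\perp(y+y')$ gives $\ip{x}{y}=\ip{x'}{y'}$. Conversely, both conditions hold if $\ip{x}{y}=\ip{x'}{y'}$ with $x,y$ on the first axis and $x',y'$ on the second. To force $\ip{x}{y}=\ip{z}{e}$, add vertices $z',e'$ and force both sides to equal $\ip{z'}{e'}$.

Each equation of $\psi$ gets its own gadget, together with its own copy of an edge $Oe$ of length $1$. Given an $M$-bounded solution, we put $e$ and the variables on the first axis, and put each $z',e'$ at the positions of $z,e$ on the second axis. This extends to a realization in $\R^3$.

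If $\varphi$ is not satisfiable, then every placement in $\R^d$ violates an edge in at least an $\alpha$ fraction of the gadgets. The gadgets have bounded size, and $n\le d^{\mathcal{O}(1)}$. So the theorem holds for small enough $c$.
\end{proof}

\subsection{Prescribed inner products}

A \emph{Gram instance} is a loopless multigraph with a rational squared length for each vertex and a rational inner product for each edge, such that the resulting $2\times2$ matrix on each edge is positive semidefinite. A \emph{labelling} gives each vertex a vector of the prescribed length. It satisfies an edge if the inner product is as prescribed.

\begin{lemma}\label{lem:gram}
There is a constant $\beta>0$ such that, given $\varphi$ and $d$, we can compute in time polynomial in $|\varphi|$ and $d$ a Gram instance such that:
\begin{itemize}
\item if $\varphi$ is satisfiable, then some labelling in $\R^{100}$ satisfies every edge,
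\item otherwise, every labelling in $\R^d$ violates at least a $\beta$ fraction of the edges.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\psi$ and $M$ from Theorem~\ref{thm:vector}. Create a unit vertex $e$, and unit vertices $x^+,x^-$ for each variable $x$. We read $x$ as $\frac M2(x^++x^-)$.

A linear equation says that some vector has squared length zero. So each equation of $\psi$ is equivalent to a condition
\[\sum_{j=1}^{49}\lambda_j\ip{p_j}{q_j}=0,\]
where the $\lambda_j$ are rational and $(p_j,q_j)$ runs over the ordered pairs from a list of seven unit vertices, possibly with repeats. For each equation we add vertices $g_j,g_j'$ of squared length $98$, vertices $a_j,b_j$ of squared length $99$, and vertices $A,B$ of squared lengths $99\sum_j\lambda_j^2$ and $99\cdot49$. We prescribe that:
\begin{itemize}
\item $g_j$ and $g_j'$ are orthogonal to $p_j$, to $q_j$ and to each other,
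\item the $98$ vectors $a_j,b_j$ are pairwise orthogonal, except that no $\ip{a_j}{b_j}$ is prescribed,
\item $\ip{a_j}{p_j}=\ip{b_j}{q_j}=1$ and $\ip{a_j}{g_j}=\ip{b_j}{g_j'}=98$,
\item $\ip{A}{a_j}=99\lambda_j$, $\ip{B}{b_j}=99$ and $\ip{A}{B}=0$.
\end{itemize}
If all these hold, then expanding squared lengths shows that $a_j=p_j+g_j$, $b_j=q_j+g_j'$, $A=\sum_j\lambda_ja_j$ and $B=\sum_jb_j$. Therefore
\[0=\ip{A}{B}=\sum_j\lambda_j\ip{a_j}{b_j}=\sum_j\lambda_j\ip{p_j}{q_j}.\]
All gadgets have the same constant size, so soundness follows from $\UNSAT_d(\psi)\ge\alpha$.

Given an $M$-bounded solution, put $e=(1,0)$ and $x^\pm=(x/M,\pm\sqrt{1-x^2/M^2})$ in $\R^2$. For each gadget, we choose the $g_j,g_j'$ in the orthogonal complement $\R^{98}$, and define $a_j,b_j,A,B$ by the formulas above. The first two items then dictate the Gram matrix of the $g_j,g_j'$. It has $98$ on the diagonal and entries in $[-1,1]$ elsewhere. So it is positive definite, and the required vectors exist.

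Finally, each equation of $\psi$ has a $1$-bounded solution on its own. So each gadget is satisfiable on its own, and the matrices on its edges are positive semidefinite.
\end{proof}

With $d=|\varphi|$, this lemma shows that the least rank of a positive semidefinite completion is also $\ER$-hard to approximate within a polynomial factor.

\section{The line test}\label{sec:line}

We now prove Theorem~\ref{thm:main}. Fix $0<\epsilon<\frac12$, and set
\[T=\lceil6/\epsilon\rceil,\qquad h=T!,\qquad\delta=\frac{\epsilon}{2T^3}.\]
Take the Gram instance from Lemma~\ref{lem:gram} with $d=\max(|\varphi|,2)$.

\paragraph{The game.}

The verifier picks a random edge and a random endpoint of it. The first prover gets the edge, and must answer with two vectors in $\R^d$ that have the prescribed lengths and inner product. The second prover gets the endpoint, and must answer with the vector that the first prover gave it.

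This is a projection game. We may assume that the second prover's answers have the prescribed lengths, so they form a labelling. If $\varphi$ is not satisfiable, the value is therefore at most $1-\beta/2$. By Lemma~\ref{lem:repetition}, we can fix $k$, depending only on $\epsilon$, so that the $k$-fold repetition then has value less than $\delta/2$.

A first question in the repeated game is a tuple $u$ of $k$ edges. We index their endpoints by $J=[k]\times\{0,1\}$. The second question is the tuple $v$ of endpoints $(i,\theta_i)$, for a random $\theta\in\{0,1\}^k$. There are no loops, so $u$ and $v$ determine $\theta$.

Let $\Gamma_u$ be the block diagonal bilinear form on $\R^J$ whose $i$th block is the matrix of the $i$th edge, and write $\Gamma_u(y)=\Gamma_u(y,y)$. For $a\in\Z^k$, let $a^\theta\in\Z^J$ have entry $a_i$ at $(i,\theta_i)$ for each $i$, and zero elsewhere. We write $\one_j$ for a standard basis vector.

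\paragraph{Defining the linkage.}

The constants $N_1$ and $N_2$ will be chosen below, depending only on $\epsilon$. A \emph{sample} consists of $T$ independent blocks. Block $t$ consists of a random pair $(u_t,\theta_t)$ as in the repeated game, a uniform $a_t\in[N_1]^k$, and a uniform $b_t\in[N_2]^J$.

A sample determines $T$ vertices $P_1,\dots,P_T$. The vertex $P_s$ is the tuple $(s;z_1,\dots,z_T)$, where
\[z_s=(v_s,a_s),\qquad z_t=\Big(u_t,\ b_t+\frac{h}{s-t}\,a_t^{\theta_t}\Big)\quad\text{for }t\ne s.\]
Equal tuples from different samples are the same vertex. For each sample and each $r<s$, the linkage $\mathcal{L}$ has an edge $P_rP_s$ of squared length
\[(s-r)^2\sum_{t=1}^T\Gamma_{u_t}(b_t).\]
The tuples $P_r$ and $P_s$ together determine every $u_t$ and $b_t$, so parallel edges have equal lengths. The number of samples is polynomial in $|\varphi|$.

\begin{lemma}\label{lem:linecomplete}
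If $\varphi$ is satisfiable, then $\mathcal{L}$ is realizable in $\R^D$ with $D=100kT$.
\end{lemma}

\begin{proof}
Fix a satisfying labelling in $\R^{100}$. For a question $u$, let $p_{i,0},p_{i,1}$ be the vectors on its $i$th edge, and define $\sigma_u(y)=(y_{i,0}p_{i,0}+y_{i,1}p_{i,1})_{i\in[k]}\in\R^{100k}$. Then $\|\sigma_u(y)\|^2=\Gamma_u(y)$, and $\sigma_u(a^\theta)$ depends only on $v$ and $a$.

Place $P_s$ at the point of $(\R^{100k})^T$ whose $t$th component is $\sigma_{u_t}(h\,a_t^{\theta_t}+(s-t)b_t)$. This depends only on the tuple $P_s$. The difference between the positions of $P_s$ and $P_r$ is $(s-r)(\sigma_{u_t}(b_t))_{t\in[T]}$, which has the required length.
\end{proof}

\paragraph{Verifying the test.}

The vertices of a sample are meant to lie on a line. We show that realizing just three of them is already hard.

\begin{lemma}\label{lem:linesound}
For suitable $N_1$ and $N_2$ the following holds. Suppose that a placement $\pi$ of $\mathcal{L}$ in $\R^d$ realizes, for at least an $\epsilon/2$ fraction of the samples, all three edges of some triangle $P_rP_sP_t$. Then $\varphi$ is satisfiable.
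\end{lemma}

\begin{proof}
We will win the repeated game with probability at least $\delta/2$.

\emph{Reducing to one block.} There are fixed $r<s<t$ whose triangle is realized with probability at least $\delta$. Fix all blocks other than block $t$ so that this remains true, and write $(u,\theta,a,b)$ for block $t$. Put $h_1=\frac h{r-t}$, $h_2=\frac h{s-t}$ and $\kappa=h_2-h_1$. These are non-zero integers.

Now $P_t$ depends only on $(v,a)$, while $P_r$ depends only on $(u,b+h_1a^\theta)$ and $P_s$ only on $(u,b+h_2a^\theta)$. So we can define
\[F_v(a)=\frac{\pi(P_t)}{h},\qquad G_u(b+h_1a^\theta)=\frac{\pi(P_r)}{r-t},\qquad H_u(b+h_2a^\theta)=\frac{\pi(P_s)}{s-t},\]
and extend $G_u$ and $H_u$ by zero to $\Z^J$.

If the triangle is realized, then it is tight in the triangle inequality. So the vectors $\frac{\pi(P_r)-\pi(P_t)}{r-t}$ and $\frac{\pi(P_s)-\pi(P_t)}{s-t}$ are equal. Their squared length is $\Gamma_u(b)+C$, where the constant $C$ comes from the fixed blocks. With $y=b+h_1a^\theta$, this says that
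\begin{align}
G_u(y)+\kappa F_v(a)&=H_u(y+\kappa a^\theta),\label{eq:linear}\\
\|G_u(y)-h_1F_v(a)\|^2&=\Gamma_u(y-h_1a^\theta)+C.\label{eq:length}
\end{align}
Call $(u,\theta,a,y)$ \emph{good} if both equations hold. From now on, let $y$ be uniform in $[N_2]^J$ and independent of $(u,\theta,a)$. We take $N_2$ to be a multiple of $N_1$, so large that this changes the distribution by at most $\delta/8$. Then a random tuple is good with probability at least $\frac78\delta$.

Fix $u$ and $\theta$, and suppose that all four pairs in $\{a,a'\}\times\{y,y'\}$ are good. The alternating sum of the four copies of \eqref{eq:length} gives
\begin{equation}\label{eq:rectangle}
\ip{G_u(y')-G_u(y)}{F_v(a')-F_v(a)}=\Gamma_u\big(y'-y,(a'-a)^\theta\big).
\end{equation}

\emph{Cells and slopes.} Let $\gamma=\frac{\delta}{16k}$ and $R=\lceil(32k/\delta)^2\rceil$. For $j\in J$, a \emph{$j$-cell of $G_u$} is an $R$-term arithmetic progression in $[N_2]^J$, parallel to $\one_j$, on which $G_u$ is an affine function of the $j$th coordinate. We also require that the slope of this function, which is a vector in $\R^d$, has the length prescribed for the endpoint $j$. For $i\in[k]$, we define \emph{$i$-cells of $F_v$} in $[N_1]^k$ in the same way, using the length prescribed for the $i$th vertex of $v$.

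For each $(u,j)$ and each $(v,i)$, fix a maximal family of disjoint cells. If $y$ lies in one of the chosen $j$-cells, let $\xi_{u,y}(j)$ be its slope. If $a$ lies in one of the chosen $i$-cells, let $\zeta_{v,a}(i)$ be its slope. Otherwise these vectors are undefined.

\emph{Slopes are usually defined.} The Furstenberg--Katznelson theorem \cite{FK78} says that for each finite $X\subseteq\Z^2$ and all large enough $N_1$, every subset of $[N_1]^2$ of density at least $\gamma$ contains a set $x+mX$ with $m$ a positive integer. We choose $N_1$ so that this holds for $X=\{(l,\kappa l'):0\le l,l'<R\}$, for each of the finitely many possible values of $\kappa$.

Fix $i$, and write $j=(i,\theta_i)$. We claim that the probability that the tuple is good but $\xi_{u,y}(j)$ is undefined is at most $\gamma$. Suppose not. Then we can fix $u$, $\theta$ and all coordinates except $a_i$ and $y_j$, and restrict $y_j$ to an interval of length $N_1$, so that this event has density at least $\gamma$. So the event holds on a whole grid
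\[a_i=a^*+ml,\qquad y_j=y^*+m\kappa l',\qquad 0\le l,l'<R.\]
Let $f_l$ and $g_{l'}$ be the values of $F_v$ and $G_u$ on this grid. By \eqref{eq:linear}, $g_{l'}+\kappa f_l$ depends only on $l+l'$. Hence $g_{l'+1}-g_{l'}=\kappa(f_{l+1}-f_l)$ for all $l,l'\le R-2$. So $F_v$ and $G_u$ are affine on the two progressions, with a common slope $\xi$. By \eqref{eq:rectangle}, $\|\xi\|^2=\Gamma_u(\one_j)$.

So both progressions are cells. The cell of $G_u$ is disjoint from the chosen $j$-cells, which contradicts maximality. This proves the claim. The same argument, using the cell of $F_v$, shows that the tuple is good but $\zeta_{v,a}(i)$ is undefined with probability at most $\gamma$.

\emph{Slopes are usually consistent.} Fix $i$, and let $j$ be either $(i,0)$ or $(i,1)$. Consider the event that the tuple is good, $\xi_{u,y}(j)$ and $\zeta_{v,a}(i)$ are defined, and the equation
\begin{equation}\label{eq:consistent}
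\ip{\xi_{u,y}(j)}{\zeta_{v,a}(i)}=\Gamma_u(\one_j,\one_{(i,\theta_i)})
\end{equation}
fails. For fixed $u$ and $\theta$, the pairs $(a,y)$ where both slopes are defined are partitioned into products of two chosen cells. If \eqref{eq:consistent} fails on such a product, then by \eqref{eq:rectangle} its good pairs form an $R\times R$ bipartite graph without a $4$-cycle. Such a graph has at most $2R^{3/2}$ edges \cite{KST54}. So the event has probability at most $2/\sqrt R$.

\emph{The strategy.} The second prover picks a random $a$ and answers $\zeta_{v,a}(i)$ in copy $i$, if this is defined. The first prover picks a random $y$. In copy $i$, it gives a legal answer that agrees with whichever of $\xi_{u,y}(i,0)$ and $\xi_{u,y}(i,1)$ are defined, if there is one. All other answers are arbitrary.

With probability at least $\frac78\delta-k(2\gamma+4/\sqrt R)\ge\delta/2$, the tuple is good and none of the events above occurs. Suppose this happens, and fix $i$. The vectors $\xi_{u,y}(i,\theta_i)$ and $\zeta_{v,a}(i)$ are defined. By \eqref{eq:consistent}, their inner product equals their common squared length, so they are equal.

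If the slope at the other endpoint is defined, then \eqref{eq:consistent} shows that the first prover's two slopes form a legal answer. If it is not defined, then the one slope extends to a legal answer, because $d\ge2$ and the matrix of the edge is positive semidefinite. So the provers win every copy. By the choice of $k$, $\varphi$ is satisfiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (b), we use $\mathcal{L}$. Completeness is Lemma~\ref{lem:linecomplete}. By Mantel's theorem, a triangle-free graph on $T$ vertices has at most $T^2/4$ edges. This is at most a $\frac12+\frac\epsilon2$ fraction of all pairs. So a placement in $\R^d$ that realizes a $\frac12+\epsilon$ fraction of the edges realizes a triangle in at least an $\epsilon/2$ fraction of the samples. By Lemma~\ref{lem:linesound}, $\varphi$ is then satisfiable.

For (a), we form a simple graph $\mathcal{L}'$. For each sample and each $s\in[T]$, it has a separate copy of the vertex $P_s$. Two copies are joined if their originals are adjacent in $\mathcal{L}$, by an edge of the same length. A realization of $\mathcal{L}$ gives one of $\mathcal{L}'$.

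Suppose that a set $S$ with at least an $\epsilon$ fraction of the vertices of $\mathcal{L}'$ induces a linkage realizable in $\R^d$. Place each vertex of $\mathcal{L}$ at the position of one of its copies in $S$, or anywhere if it has none. This realizes every edge between vertices that have copies in $S$. On average, at least $\epsilon T$ of the copies made for a sample lie in $S$. So at least three of them do, with probability at least $\epsilon-2/T\ge\epsilon/2$. Again $\varphi$ is satisfiable by Lemma~\ref{lem:linesound}.

In both cases $n\le d^{\mathcal{O}_\epsilon(1)}$, so $n^c\le d$ for some $c>0$ depending only on $\epsilon$.
\end{proof}

\section{Three real queries}\label{sec:queries}

In this section we prove Theorem~\ref{thm:queries}. Fix $0<\epsilon<1$, and let $l=\lceil16/\epsilon\rceil$ and $N=l^2$.

\paragraph{The game.}

Apply Theorem~\ref{thm:vector} with $d=1$. Replace each equation $xy=z$ by $s=x+y$ and $s^2=x^2+y^2+2z$, with a new variable $s$. The gap is now at least $\alpha/2$, and every equation is an affine relation among at most four variables and their squares.

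The verifier picks a random equation and a random variable in it. The first prover gets the equation, and gives two real numbers for each of its variables. The equation must hold when these are substituted for the variable and for its square. The second prover gets the variable and gives a real number $\xi$. The verifier checks that the first prover's pair for that variable is $(\xi,\xi^2)$.

This is a projection game, of value at most $1-\alpha/8$ if $\varphi$ is not satisfiable. Fix $k$ so that its $k$-fold repetition then has value less than $\frac{\epsilon}{8l}$.

\paragraph{The test.}

Let $u$ be a tuple of $k$ equations. Take an indeterminate $X_{i,x}$ for each $i\in[k]$ and each variable $x$ of the $i$th equation. Let $\Lambda_u$ be the group of integer polynomials of degree at most $2$ in these indeterminates, modulo those in the rational span of the polynomials defining the $k$ equations. This is a free abelian group. Up to renaming variables there are only finitely many cases, and in each case we fix an identification of $\Lambda_u$ with some $\Z^K$. Let $Y_u=[N_2]^K$. Here $N_1$ and then $N_2$ will be large constants.

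For a second question $v=(v_1,\dots,v_k)$ and $a\in[N]^k$, write $\ell=\sum_ia_iX_{i,v_i}$. The test picks $(u,v)$ as in the repeated game, and uniform $a\in[N]^k$, $(c_0,c_1,c_2)\in[N_1]^3$ and $y\in Y_u$. It checks the equation
\[G_u(y+c_0+c_1\ell+c_2\ell^2)=G_u(y)+c_0+c_1F_v(a)+c_2F_v(a)^2\]
in the real variables $G_u(\cdot)$ and $F_v(\cdot)$. Our system lists all outcomes of the test, with repeats in proportion to their probabilities. It has polynomial size. If $\varphi$ is satisfiable, then evaluating $y$ and $\ell$ at a solution gives values $G_u(y)$ and $F_v(a)$ that satisfy every equation.

\paragraph{Verifying the test.}

Fix an assignment and a question $u$. Extend $G_u$ by zero to $\Lambda_u$. Write $\hat y=(y,G_u(y))$, and let $\mathcal{G}\subseteq\Lambda_u\times\R$ be the set of all $\hat y$. The \emph{generators} of a pair $j=(v,a)$ are
\[(1,1),\qquad(\ell,F_v(a)),\qquad(\ell^2,F_v(a)^2).\]
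Let $Q_j$ be their combination with uniform coefficients from $[N_1]^3$. So the test checks that $\hat y+Q_j\in\mathcal{G}$.

Say that $j$ is \emph{active} at $y\in Y_u$ if $\Pr[\hat y+Q_j\in\mathcal{G}]\ge\epsilon/2$. Say that $y$ is \emph{regular} if there is a homomorphism $L_y:\Lambda_u\to\R$ whose graph contains the generators of all pairs active at $y$.

\begin{lemma}\label{lem:regular}
There are $N_1$ and $N_2$, depending only on $\epsilon$, such that for every assignment and every $u$, at most an $\epsilon/4$ fraction of the $y\in Y_u$ are not regular.
\end{lemma}

\begin{proof}
Suppose otherwise. There are at most $(4N)^k$ pairs $j$. So there is a set $Y_0\subseteq Y_u$ of density at least $\tau_0=\frac\epsilon4\,2^{-(4N)^k}$, whose points are not regular and all have the same active pairs $j_1,\dots,j_m$.

Homomorphisms to $\R$ extend from subgroups. Since the points of $Y_0$ are not regular, some integer combination of the $3m$ generators must equal $(0,\xi)$ with $\xi\ne0$. We can take the coefficient vector of this combination from a fixed basis of the lattice of relations among the first coordinates. So the coefficients are bounded in terms of $k$ and $N$.

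Put $\kappa_i=\epsilon^2\tau_{i-1}/16$ and $\tau_i=\kappa_i\tau_{i-1}$. Write $Q_i$ and $Q_i'$ for independent copies of $Q_{j_i}$. For $i=1,\dots,m$, define
\[Y_i=\big\{y\in Y_{i-1}:\Pr[\hat y+Q_i-Q_i'\in\hat Y_{i-1}]\ge\kappa_i\big\},\qquad\text{where }\hat Y_{i-1}=\{\hat y:y\in Y_{i-1}\}.\]
We show by induction that $Y_i$ has density at least $\tau_i$. For $g\in\mathcal{G}$, let $\nu(g)=\sum_{y\in Y_{i-1}}\Pr[\hat y+Q_i=g]$. Since $j_i$ is active, $\sum_g\nu(g)\ge\frac\epsilon2|Y_{i-1}|$. If $N_2$ is large compared to $N_1$, then $\nu$ is supported on at most $2|Y_u|$ points. By Cauchy--Schwarz,
\[\sum_{y\in Y_{i-1}}\Pr[\hat y+Q_i-Q_i'\in\hat Y_{i-1}]\ge\sum_g\nu(g)^2\ge\frac{\epsilon^2|Y_{i-1}|^2}{8|Y_u|}\ge2\kappa_i|Y_{i-1}|.\]
So $|Y_i|\ge\kappa_i|Y_{i-1}|$, as required.

Take $y\in Y_m$ and let $Z=\hat y+\sum_i(Q_i-Q_i')$, with all terms independent. Adding the terms in the order $m,\dots,1$ shows that $\Pr[Z\in\mathcal{G}]\ge\kappa$, where $\kappa=\kappa_1\cdots\kappa_m$. This is bounded below independently of $N_1$ and $N_2$.

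For an integer $q$ with $0\le q\le\lceil2/\kappa\rceil$, subtracting $(0,q\xi)$ from $Z$ amounts to a bounded translation of the coefficients of $Q_1,\dots,Q_m$. If $N_1$ is large, this changes the distribution by at most $\kappa/2$. So $Z\in\mathcal{G}+(0,q\xi)$ with probability at least $\kappa/2$ for each such $q$. These events are disjoint, because $\mathcal{G}$ is the graph of a function. Their probabilities add up to more than $1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:queries}]
Suppose that an assignment passes the test with probability at least $\epsilon$. Then $(v,a)$ is active at $y$ with probability at least $\epsilon/2$. By Lemma~\ref{lem:regular}, it is active at a regular $y$ with probability at least $\epsilon/4$. So with probability at least $\epsilon/8$ over $(u,v,y)$, the point $y$ is regular and $(v,a)$ is active for at least an $\epsilon/8$ fraction of the $a$.

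Suppose this happens. Then $L_y(1)=1$, and for these $a$ we have $L_y(\ell)=F_v(a)$ and $L_y(\ell^2)=L_y(\ell)^2$. The last equation is quadratic in $a$, and $\epsilon/8>2/N$, so it holds identically. In particular, $L_y(X_{i,v_i}^2)=L_y(X_{i,v_i})^2$ for each $i$.

Let $\mathrm{List}(v)$ be the set of $\xi\in\R^k$ such that $F_v(a)=\sum_ia_i\xi_i$ for at least an $\epsilon/8$ fraction of the $a$. It contains $(L_y(X_{i,v_i}))_{i\in[k]}$. It has fewer than $l$ elements, since the agreement sets of $l$ elements would cover at least a fraction $\frac{l\epsilon}{8}-\frac{l^2}{2N}>1$ of $[N]^k$.

The second prover answers with a random element of $\mathrm{List}(v)$. The first prover picks a random $y$, and answers with the pairs $(L_y(X_{i,x}),L_y(X_{i,x}^2))$ if $y$ is regular. In the event above these answers are legal, because $L_y$ is defined on $\Lambda_u$ and $L_y(1)=1$. So the provers win with probability at least $\frac\epsilon{8l}$. By the choice of $k$, $\varphi$ is satisfiable.
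\end{proof}

\end{document}
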